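\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathbb C}
\newcommand{\bfx}{\mathbf x}
\newcommand{\bfy}{\mathbf y}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ret}{ret}

\begin{document}

\title[Local complexity of algebraic numbers]{On the local complexity of the expansions of algebraic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\xi$ be an irrational real algebraic number of degree $d$ and $b\ge2$ an integer. Cut the first $N$ digits of the $b$-ary expansion of $\xi$ into $m$ words, each having at most $kn$ distinct subwords of length $n$ for every $n$. We show that $km\ge N^{c/(d^3k)}$ for large $N$, where $c>0$ is an absolute constant. Hence the Adamczewski--Bugeaud theorem on the transcendence of irrational numbers of linear complexity remains true when $N^{o(1)}$ of the first $N$ digits are changed, inserted or deleted. The proof does not use the Subspace Theorem. It rests on an interpolation determinant and an asymptotically sharp zero estimate.
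\end{abstract}

\maketitle

\section{Introduction}

Let $b\ge2$ be an integer and $\xi$ an irrational real number. Write
$$
\xi=\lfloor\xi\rfloor+\sum_{j\ge1}\frac{x_j}{b^j},\qquad x_j\in\{0,1,\dots,b-1\},
$$
and $\bfx=x_1x_2\ldots$ For a finite or infinite word $\bfy$, let $p(n,\bfy)$ be the number of its distinct subwords of length $n$. Given a positive integer $k$, we say that $\bfy$ is \emph{$k$-linear} if $p(n,\bfy)\le kn$ for every $n\ge1$. Sturmian words and automatic words are $k$-linear for a suitable $k$, and the $1$-linear words are the constant ones.

A word with few subwords contains early repetitions, and these produce good rational approximations to $\xi$. In this way Bugeaud, Kaneko and Kim \cite{BKK} proved that $\limsup p(n,\bfx)/n\ge4/3$ whenever $\xi$ has irrationality exponent $2$. For algebraic numbers, which are expected to be normal, the Subspace Theorem gives more.

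\begin{theorem}[\cite{AB}]\label{thmAB}
If $\xi$ is an irrational algebraic number, then $p(n,\bfx)/n$ tends to infinity.
\end{theorem}

Quantitative forms of the Subspace Theorem lead to the following complements. The first is due to Stephan \cite{St}, after Bugeaud and Evertse \cite{BE} had treated $\eta<1/11$. The second is from \cite{BE}.

\begin{theorem}[\cite{BE,St}]\label{thmBE}
Let $\xi$ be an irrational algebraic number. For every $\eta<1/2$ we have $p(n,\bfx)>n(\log n)^\eta$ for infinitely many $n$. Moreover, the number of $j\le N$ with $x_j\ne x_{j+1}$ is $\gg(\log N)^{3/2}(\log\log N)^{-1/2}$.
\end{theorem}

These results need a repetition near position $t$ of length at least $t$ divided by a power of $\log t$. All such repetitions can be destroyed by altering a power of $\log N$ of the first $N$ digits. Transcendence criteria which tolerate mismatches go back to Corvaja and Zannier \cite{CZ} and are unified by Nguyen \cite{Ng}, but they require the mismatches in a repetition to lie in a bounded number of intervals. Lower bounds by a power of $N$ are known for the number of nonzero digits \cite{BBCP} and, for a special class of algebraic numbers, for the number of digit changes \cite{Ka}. They compare $\bfx$ with constant words only.

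In this paper we obtain a power of $N$ against all words of linear complexity. Below, $c$ and $C$ denote positive absolute constants.

\begin{theorem}\label{thm1}
Let $\xi$ be an irrational real algebraic number of degree $d$. There is an effectively computable $N_0=N_0(\xi,b)$ with the following property. If $N\ge N_0$ and $x_1\ldots x_N$ is the concatenation of $m$ words which are $k$-linear, then
$$
km\ge N^{c/(d^3k)}.
$$
\end{theorem}

The $m$ words may be unrelated to each other, and $k$ may depend on $N$. The two extreme cases already improve Theorem~\ref{thmBE}: taking $m=1$ gives $p(n,\bfx)\gg n\log n/\log\log n$ for infinitely many $n$, and taking $k=1$ gives at least $N^{c/d^3}-1$ digit changes. Our main interest is in the case where $k$ is fixed but arbitrary and $m$ is large. It shows that the transcendence statement in Theorem~\ref{thmAB} is stable under errors.

\begin{corollary}\label{cor1}
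Let $\bfy$ be an infinite word with $p(n,\bfy)=O(n)$. Let $\bfx$ be an infinite word over $\{0,1,\dots,b-1\}$ which is not ultimately periodic. Assume that, for every $\delta>0$, there are infinitely many $N$ such that $x_1\ldots x_N$ can be obtained from a subword of $\bfy$ by changing, inserting or deleting at most $N^\delta$ letters. Then $\sum_{j\ge1}x_jb^{-j}$ is transcendental.
\end{corollary}

For instance, we get a transcendental number by altering the Thue--Morse word in any way at the positions $\lfloor j^{\log\log j}\rfloor$, $j\ge3$.

There is also a statistical version, in which nothing is assumed about most of the digits.

\begin{theorem}\label{thm2}
Let $\xi$ be an irrational real algebraic number of degree $d$, let $\bfy$ be a $k$-linear word and let $0<\delta<1$. The set of positive integers $t$ such that $x_{t+1}\ldots x_{t+\lceil t^{1-\delta}\rceil}$ is a subword of $\bfy$ has upper logarithmic density at most $C\sqrt{d^3k\delta}$.
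\end{theorem}

Both theorems follow from an estimate for the recurrence time
$$
\ret(t,n)=\inf\{s\ge1 : x_{t+s+1}\ldots x_{t+s+n}=x_{t+1}\ldots x_{t+n}\}.
$$
For real numbers $1\le k\le m$, put
$$
\cT(k,m)=\{t\ge1:\ret(t,\lceil t/m\rceil)\le kt/m\}.
$$

\begin{theorem}\label{thm3}
Let $\xi$ be an irrational real algebraic number of degree $d$. There is an effectively computable $m_0=m_0(\xi,b)$ such that, for $m\ge m_0$ and $1\le k\le m$,
$$
\sum_{t\in\cT(k,m)}\frac1t\le Cd^3k\log m.
$$
\end{theorem}

The essential point is that the bound is logarithmic in $m$. This comes from the next statement, where $\|\cdot\|$ is the distance to the nearest integer.

\begin{theorem}\label{thm4}
Let $\xi$ be an irrational real algebraic number of degree $d$. There is an effectively computable $\eps_0=\eps_0(\xi,b)>0$ with the following property. Let $0<\eps\le\eps_0$ and $0\le\rho\le1-\eps$. Let $t_i\ge1$ and $t_i'\ge0$, for $1\le i\le n$, be integers such that $t_{i+1}\ge(1+\eps)t_i$ for $i<n$ and
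$$
|t_i'-\rho t_i|\le\frac{\eps t_i}{16d},\qquad
\|(b^{t_i}-b^{t_i'})\xi\|\le b^{-\eps t_i}\qquad(1\le i\le n).
$$
Then $n\le2500\,d^2\eps^{-1}\log(1/\eps)$.
\end{theorem}

In other words, the exponents $t$ of the solutions are covered by intervals of total logarithmic length $O(\log(1/\eps))$. The quantitative Subspace Theorem \cite{EF,St} gives $O(\eps^{-2}\log^2(1/\eps))$.

Our method has limits. The exponent in Theorem~\ref{thm1} depends on $d$, so we do not obtain the transcendence of $\sum b^{-j^3}$. It also depends on $k$, so we do not obtain a bound of the form $p(n,\bfx)\ge n^{1+\delta}$.

We prove Theorem~\ref{thm4} by means of an interpolation determinant. This tool was introduced by Laurent \cite{La} and applied to Roth's theorem by Corvaja \cite{Co}. From the recent proof that $\pi$ has irrationality exponent $2$ \cite{OAI} we borrow the use of a weighted total degree and of multiples of the approximations. The divisibility of such determinants by primes dividing $b$ was exploited in \cite{Pi,Yu}. These works take approximations of widely separated heights, which we cannot afford.

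Two ingredients replace the separation. First, we interpolate at the points of a large progression which is almost invariant under translation by each conjugate of $\xi$, so that the conjugates cost almost nothing. Second, we prove a zero estimate for such sets, with weights close to each other, which loses only a factor arbitrarily close to $1$. Its hypothesis involves an iterated sumset, as in Philippon's zero estimate \cite{Ph}. Its sharpness comes from an argument of K\"uchle \cite{Ku} on Seshadri constants at general points.

\section{Auxiliary lemmas}

In this section and the next, $\ell\ge2$ is an integer and $\mathbf t=(t_1,\dots,t_\ell)$ is an increasing tuple of positive integers. For a subset $\cS$ of a vector space and $j\ge1$, we write $j\cS$ for the sumset $\cS+\dots+\cS$ with $j$ terms.

\subsection{Weighted degrees and multiplicities}

Let $\mathbf f$ be a tuple of positive weights and $P$ a nonzero complex polynomial in as many variables. We let $\deg_{\mathbf f}P$ be the maximum of $\mathbf f\cdot\alpha$ over the exponents $\alpha$ of the monomials of $P$. For a point $z$ and a nonempty finite set $\cS$, we put
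$$
\ord_{\mathbf f}(P,z)=\min\{\mathbf f\cdot\beta:\partial^\beta P(z)\ne0\},\qquad
\ord_{\mathbf f}(P,\cS)=\min_{z\in\cS}\ord_{\mathbf f}(P,z).
$$
In $w$ variables, the number of exponents $\alpha$ with $\mathbf f\cdot\alpha\le H$ is asymptotic to $H^w/(w!f_1\cdots f_w)$ as $H\to\infty$. The mean of $\mathbf f\cdot\alpha$ over them is asymptotic to $wH/(w+1)$.

Let $\mathcal C\subset\CC^\ell$ be an irreducible algebraic curve. Let $\nu$ run over the valuations attached to the points of its smooth projective model, with $\nu(0)=+\infty$. We set
$$
\deg\mathcal C=\sum_\nu\max\Bigl\{0,\max_i\frac{-\nu(X_i)}{t_i}\Bigr\},\qquad
\mult_z\mathcal C=\sum_\nu\max\Bigl\{0,\min_i\frac{\nu(X_i-z_i)}{t_i}\Bigr\},
$$
and $\mult_\cS\mathcal C=\sum_{z\in\cS}\mult_z\mathcal C$. The number $\deg\mathcal C$ is positive and invariant under translation. A nonzero rational function has as many zeros as poles. Hence, if $P$ does not vanish identically on $\mathcal C$, then
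\begin{equation}\label{bezout}
\ord_{\mathbf t}(P,\cS)\,\mult_\cS\mathcal C\le\deg_{\mathbf t}P\,\deg\mathcal C.
\end{equation}

We use twice the following fact from linear algebra. Given two chains of subspaces of a finite-dimensional vector space, there is a basis such that each member of either chain is spanned by a subset of it.

\subsection{Sums of base loci}

\begin{lemma}\label{sumloci}
Let $\mathbf f,\mathbf g$ be $w$-tuples of positive weights and let $\vartheta>0$. For a nonempty finite set $\cS\subset\CC^w$, let $B(\cS)$ be the set of common zeros of the polynomials $P\ne0$ with $\ord_{\mathbf g}(P,\cS)>\vartheta\deg_{\mathbf f}P$. Then
$$
B(\cS)+B(\cS')\subset B(\cS+\cS').
$$
\end{lemma}

\begin{proof}
Let $P$ satisfy $\ord_{\mathbf g}(P,\cS+\cS')>\vartheta\deg_{\mathbf f}P$. Consider the space of polynomials of $\mathbf f$-degree at most $\deg_{\mathbf f}P$, and choose a basis $(P_j)$ adapted to its filtrations by $\deg_{\mathbf f}$ and by $\ord_{\mathbf g}(\cdot,\cS)$. The degree of a linear combination of the $P_j$ is then the largest degree of its nonzero terms, and its order on $\cS$ is their smallest order. Write
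$$
P(Y+Z)=\sum_jP_j(Y)Q_j(Z),
$$
omitting the terms with $Q_j=0$. For all $\beta$ and $z$ we have
$$
\partial^\beta P(Y+z)=\sum_j\partial^\beta Q_j(z)P_j(Y).
$$
Suppose that $\partial^\beta Q_j(z)\ne0$. Then $\deg_{\mathbf f}P_j\le\deg_{\mathbf f}P-\mathbf f\cdot\beta$. If moreover $z\in\cS'$, then $\ord_{\mathbf g}(P_j,\cS)\ge\ord_{\mathbf g}(P,\cS+\cS')-\mathbf g\cdot\beta$. Therefore
\begin{align*}
\ord_{\mathbf g}(P_j,\cS)+\ord_{\mathbf g}(Q_j,\cS')&\ge\ord_{\mathbf g}(P,\cS+\cS')\\
&>\vartheta\deg_{\mathbf f}P\ge\vartheta(\deg_{\mathbf f}P_j+\deg_{\mathbf f}Q_j).
\end{align*}
So, for each $j$, either $P_j$ vanishes on $B(\cS)$ or $Q_j$ vanishes on $B(\cS')$. Hence $P$ vanishes on $B(\cS)+B(\cS')$.
\end{proof}

\subsection{Curves through a set with small sumset}

We call a finite subset of $\CC^\ell$ \emph{admissible} if any two distinct points of it differ in every coordinate.

\begin{lemma}\label{curves}
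Let $\Lambda>1$ and $\theta=\Lambda^{-1/\ell}$, and assume that $t_i\le\theta t_{i+1}$ for $1\le i<\ell$. Let $\cQ\subset\CC^\ell$ be admissible with $|\ell\cQ|\le\Lambda$. Then $\theta\mult_\cQ\mathcal C\le\deg\mathcal C$ for every irreducible curve $\mathcal C\subset\CC^\ell$.
\end{lemma}

\begin{proof}
Suppose that $\vartheta:=\deg\mathcal C/\mult_\cQ\mathcal C<\theta$. After removing points from $\cQ$ and translating, we may assume that $0\in\cQ\subset\mathcal C$. Applying \eqref{bezout} to a coordinate which does not vanish on $\mathcal C$ gives $\mult_0\mathcal C\le\deg\mathcal C$. Thus $\cQ$ has a second point, and all its coordinates are nonzero. Let $W$ be the linear span of $\mathcal C$ and $w=\dim W$. We regard $X_1,\dots,X_\ell$ as linear forms on $W$. None of them is zero.

For $s>0$, let $F_s$ be the span of the $X_i$ with $t_i\le s$, and $G_s$ the span of those with $t_i>s$. Choose a basis $Y_1,\dots,Y_w$ of the dual of $W$ adapted to both chains. Define $f_j$ and $g_j$ by
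$$
Y_j\in F_s\iff s\ge f_j,\qquad Y_j\in G_s\iff s<g_j.
$$
Since $F_s+G_{\theta s}$ is the whole dual space, we have
$$
\sum_{j=1}^w\log\frac{g_j}{\theta f_j}
=\int_0^\infty(\dim F_s+\dim G_{\theta s}-w)\frac{ds}s
=\int_0^\infty\dim(F_s\cap G_{\theta s})\frac{ds}s .
$$
The space $F_s\cap G_{\theta s}$ contains $X_i$ when $t_i\le s<t_i/\theta$, and these $\ell$ intervals are disjoint. So the integral is at least $\log\Lambda$, that is,
\begin{equation}\label{ratio}
\prod_{j=1}^w\frac{g_j}{f_j}\ge\theta^w\Lambda.
\end{equation}

Identify $W$ with $\CC^w$ by means of the $Y_j$ and use the notation of Lemma~\ref{sumloci}. The form $Y_j$ is a combination of the $X_i$ with $t_i\le f_j$, and also of the $X_i$ with $t_i\ge g_j$. Counting zeros and poles as for \eqref{bezout}, we get
$$
\ord_{\mathbf g}(P,\cQ)\mult_\cQ\mathcal C\le\deg_{\mathbf f}P\,\deg\mathcal C
$$
for every $P\in\CC[Y_1,\dots,Y_w]$ which does not vanish on $\mathcal C$. This means that $\mathcal C\subset B(\cQ)$. By Lemma~\ref{sumloci}, we have $w\mathcal C\subset B(w\cQ)$.

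The Zariski closures $W_j$ of the sets $j\mathcal C$ are irreducible and increase with $j$. If $W_j=W_{j+1}$, then $W_j$ is stable under addition. With any point $y$ it then contains all positive integer multiples of $y$, hence the line $\CC y$. So $W_j$ is a linear space, and $W_j=W$. It follows that $W_w=W$, and therefore $B(w\cQ)=W$.

On the other hand, consider the polynomials $P$ with $\deg_{\mathbf f}P\le H$, and impose the linear conditions $\ord_{\mathbf g}(P,w\cQ)>\vartheta H$. By \eqref{ratio} and $|w\cQ|\le\Lambda$, the ratio of the number of conditions to the number of coefficients is at most $(\vartheta/\theta)^w+o(1)$ as $H\to\infty$. For large $H$ there is thus a nonzero solution, which contradicts $B(w\cQ)=W$.
\end{proof}

\section{A zero estimate and an interpolation determinant}

Throughout this section, $\cP\subset\CC^\ell$ is a nonempty admissible set and $R\ge\ell$ is an integer. We put $\Lambda=R|\cP|$ and $\theta=\Lambda^{-1/\ell}$, and we assume that
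\begin{equation}\label{hyp}
\ell^2|\ell\cP|\le\Lambda,\qquad t_i\le\theta t_{i+1}\quad(1\le i<\ell).
\end{equation}

By linear algebra, there are polynomials of degree $H$ which vanish to order $(\theta-o(1))H$ at any $\Lambda$ given points. We show that one can hardly do better on $R$ general translates of $\cP$.

\begin{proposition}\label{zero}
There exist $\tau_1,\dots,\tau_R\in\CC^\ell$ such that, with $\cZ=\bigcup_{j=1}^R(\cP+\tau_j)$, every nonzero polynomial $P$ satisfies
$$
\ord_{\mathbf t}(P,\cZ)\le\theta\,(1-1/R)^{-\ell}\deg_{\mathbf t}P.
$$
\end{proposition}

\begin{proof}
We use two standard results. First, on an irreducible projective variety of dimension $\ell$, a nef $\mathbb R$-divisor $D$ satisfies $D^{\ell-1}\cdot D'\ge0$ for every effective Cartier divisor $D'$ (Kleiman's theorem, \cite[Theorem 1.4.9]{Laz}). Second, in a proper family, a line bundle which is nef on one fibre is nef on all fibres outside a countable union of proper subvarieties of the base \cite[Proposition 1.4.14]{Laz}.

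Let $T$ be a common multiple of the $t_i$ and $\kappa=\prod_i(T/t_i)$. Embed $\CC^\ell$ in the weighted projective space $\mathbb P(1,t_1,\dots,t_\ell)$. The line bundle $A=\mathcal O(T)$ is generated by the sections $1,X_1^{T/t_1},\dots,X_\ell^{T/t_\ell}$, and $A^\ell=\kappa$. For a finite set $\cS\subset\CC^\ell$, blow up the ideals
$$
\mathfrak a_z=\bigl((X_1-z_1)^{T/t_1},\dots,(X_\ell-z_\ell)^{T/t_\ell}\bigr),\qquad z\in\cS,
$$
and let $E$ be the exceptional Cartier divisor. Each $\mathfrak a_z$ has multiplicity $\kappa$, so $(-E)^\ell=-\kappa|\cS|$. The mixed intersection numbers of $A$ and $E$ vanish.

The strict transform of a curve $\mathcal C\subset\CC^\ell$ has intersection number $T\deg\mathcal C$ with $A$ and $T\mult_\cS\mathcal C$ with $E$. Any other curve lies at infinity or in $E$, and meets both $A$ and $-E$ nonnegatively. Thus, for $\vartheta>0$, the divisor $A-\vartheta E$ is nef if and only if
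\begin{equation}\label{nef}
\vartheta\mult_\cS\mathcal C\le\deg\mathcal C\quad\text{for every irreducible curve }\mathcal C\subset\CC^\ell.
\end{equation}

If all the coordinates of $\tau_0$ are large, then $\cQ=\bigcup_{j=0}^{\ell-1}(\cP+j\tau_0)$ is an admissible union of disjoint translates, and $|\ell\cQ|\le\ell^2|\ell\cP|\le\Lambda$. By Lemma~\ref{curves}, \eqref{nef} holds for $\cS=\cQ$ and $\vartheta=\theta$. The blow-ups attached to unions of $\ell$ disjoint translates of $\cP$ are the fibres of a proper family over a Zariski open subset of $(\CC^\ell)^\ell$. Applying the second result above to every rational $\vartheta<\theta$, we see that \eqref{nef} holds with $\vartheta=\theta$ outside a countable union of proper subvarieties. We can therefore choose $\tau_1,\dots,\tau_R$ so that:
\begin{itemize}
\item[(i)] \eqref{nef} holds with $\vartheta=\theta$ for the union of any $\ell$ of the sets $\cP+\tau_j$;
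\item[(ii)] the $R\ell$ coordinates of the $\tau_j$ are algebraically independent over the field $k_0$ generated by the coordinates of the points of $\cP$.
\end{itemize}

We claim that \eqref{nef} holds for $\cS=\cZ$ and $\vartheta=\theta(1-1/R)$. Let $\mathcal C$ meet exactly $s$ of the sets $\cP+\tau_j$. If $s\le\ell$, then (i) applies. If $s>\ell$, we follow K\"uchle \cite{Ku}. Number the sets so that $\mathcal C$ meets the first $s$ of them, and so that its multiplicity is smallest on the $s$-th one. Let $\cS$ be the union of the first $s-1$ sets and let $0<\vartheta'<|\cS|^{-1/\ell}$. For large $H$, there is a nonzero polynomial $Q$ over $k_0(\tau_1,\dots,\tau_{s-1})$ with $\deg_{\mathbf t}Q\le H$ and $\ord_{\mathbf t}(Q,\cS)\ge\vartheta'H$. By (ii), it vanishes at no point of $\cP+\tau_s$, so it does not vanish on $\mathcal C$. Letting $\vartheta'$ tend to $|\cS|^{-1/\ell}$ in \eqref{bezout}, we get
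$$
\mult_\cZ\mathcal C\le\frac s{s-1}\mult_\cS\mathcal C\le\frac s{s-1}\bigl((s-1)|\cP|\bigr)^{1/\ell}\deg\mathcal C.
$$
The function $s\mapsto s(s-1)^{1/\ell-1}$ increases for $s\ge\ell$. Hence the right-hand side is at most $\frac R{R-1}\Lambda^{1/\ell}\deg\mathcal C$, and the claim follows.

Now let $\deg_{\mathbf t}P=H$ and $\ord_{\mathbf t}(P,\cZ)=H'>0$. For a large integer $q$, the polynomial $P^{qT}$ is a section of $qHA$, and it lies in $\mathfrak a_z^{qH'-\ell}$ for every $z\in\cZ$. So $qHA-(qH'-\ell)E$ is effective on the blow-up attached to $\cZ$. Intersecting it with $(A-\vartheta E)^{\ell-1}$, where $\vartheta=\theta(1-1/R)$, gives $qH\ge(qH'-\ell)\Lambda\vartheta^{\ell-1}$. We let $q\to\infty$ and use $\Lambda\theta^{\ell}=1$.
\end{proof}

From now on, assume that the coordinates of the points of $\cP$ are algebraic integers in a number field $K$. Let $H$ be large. All symbols $o(1)$ refer to $H\to\infty$, the other data being fixed. Consider the matrix with entries
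$$
\binom\alpha\beta z^{\alpha-\beta}=\frac1{\beta!}\,\partial^\beta X^\alpha(z),
$$
whose columns are indexed by the $\alpha$ with $\mathbf t\cdot\alpha\le H$, and whose rows are indexed by the pairs $(z,\beta)$ with $z\in\cZ$ and $\mathbf t\cdot\beta\le\theta(1-1/R)^{-\ell}H$. Let $M$ be the number of columns, and let $w_0\sim\ell MH/(\ell+1)$ be the sum of $\mathbf t\cdot\alpha$ over them.

By Proposition~\ref{zero}, this matrix has a nonzero $M\times M$ minor. We fix one and regard the coordinates of the $\tau_j$ as indeterminates. The minor is then a nonzero polynomial $\Delta(\tau)$ whose coefficients are algebraic integers of $K$.

By the weight of a set of pairs $(y,\beta)$ we mean the sum of $\mathbf t\cdot\beta$ over it. Suppose that $y$ is restricted to $N$ values. Among the sets of $M$ pairs, the least weight is obtained by taking the pairs with $\mathbf t\cdot\beta$ below a threshold, and this threshold is asymptotic to $N^{-1/\ell}H$. Hence
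\begin{equation}\label{minweight}
\text{$M$ such pairs have weight at least }(N^{-1/\ell}-o(1))w_0.
\end{equation}
Let $w_*$ be the weight of the rows of $\Delta$. It is at most the weight of all the rows of the matrix. With \eqref{minweight}, this gives
\begin{equation}\label{rowweight}
\theta-o(1)\le w_*/w_0\le\theta(1+\eta)+o(1),\qquad\eta=(1-1/R)^{-\ell(\ell+1)}-1.
\end{equation}

The next lemma bounds $\Delta$ in terms of the way the points cluster. The points of $\cZ$ remain labelled by $\cP\times\{1,\dots,R\}$ when $\tau$ is specialized.

\begin{lemma}\label{local}
Let $F$ be an extension of $K$ with an absolute value $|\cdot|$, and let $\tau_1,\dots,\tau_R\in F^\ell$. Let $B\ge1$ and $\lambda\ge\lambda_1\ge\dots\ge\lambda_h\ge-\lambda$. Suppose that every point $z$ of $\cZ$ is written as $z=z^{(1)}+\dots+z^{(h)}$ with
$$
|z_i^{(q)}|\le B e^{\lambda_qt_i}\qquad(1\le q\le h,\ 1\le i\le\ell).
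$$
Suppose also that, for $1\le q<h$, the tuple $(z^{(1)},\dots,z^{(q)})$ takes at most $N_q\le\Lambda$ values. Put $N_0=1$ and $N_h=\Lambda$. Then, uniformly in $\tau$,
$$
\frac\ell{w_0}\log|\Delta(\tau)|\le\sum_{q=1}^h\lambda_q\log\frac{N_q}{N_{q-1}}
+\lambda\Bigl(\frac{h\log^2\Lambda}{2\ell}+\ell\eta\Bigr)+\frac{\ell\log(2^hB)}{t_1}+o(1).
$$
\end{lemma}

\begin{proof}
For $0\le q<h$, let $I_q$ be the set of pairs $(y,\beta)$, where $y$ is a value of $(z^{(1)},\dots,z^{(q)})$ and $\mathbf t\cdot\beta\le H$. Thus $I_0$ is the set of columns of $\Delta$. Let $I_h$ be the set of its rows. Define a matrix $T_q$ with rows $I_q$ and columns $I_{q-1}$ as follows. The entry at row $(y,\beta)$ and column $(y',\alpha)$ is $\binom\alpha\beta(z^{(q)})^{\alpha-\beta}$ if $y'$ is the tuple $(z^{(1)},\dots,z^{(q-1)})$ determined by $y$, and it is $0$ otherwise. By Taylor's formula, $\Delta=\det(T_h\cdots T_1)$.

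We apply the Cauchy--Binet formula and expand all the minors. This writes $\Delta$ as a signed sum of at most $(\Lambda M)^{hM}=e^{o(w_0)}$ terms. A nonzero term is a product over $M$ chains of exponents $\beta_0\ge\beta_1\ge\dots\ge\beta_h$, which occupy $M$ distinct elements of each $I_q$. Let $w_q$ be the weight of these elements, so that $w_h=w_*$. One chain contributes at most
$$
(2^hB)^{\mathbf t\cdot\beta_0/t_1}\exp\Bigl(\sum_q\lambda_q\,\mathbf t\cdot(\beta_{q-1}-\beta_q)\Bigr).
$$
So the logarithm of the absolute value of the term is at most
$$
\frac{w_0}{t_1}\log(2^hB)+\lambda_1w_0-\sum_{q=1}^{h-1}(\lambda_q-\lambda_{q+1})w_q-\lambda_hw_*.
$$
By \eqref{minweight} and \eqref{rowweight}, we get
$$
\frac{\log|\Delta(\tau)|}{w_0}\le\sum_{q=1}^h\lambda_q\bigl(N_{q-1}^{-1/\ell}-N_q^{-1/\ell}\bigr)+\lambda\eta+\frac{\log(2^hB)}{t_1}+o(1).
$$
It remains to note that $0\le\log N-\ell(1-N^{-1/\ell})\le(\log\Lambda)^2/(2\ell)$ for $1\le N\le\Lambda$.
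\end{proof}

\section{Counting the approximations}

\begin{proof}[Proof of Theorem~\ref{thm4}]
Implied constants depend only on $\xi$ and $b$ and are effectively computable. We take $\eps$ sufficiently small in terms of them. Put
$$
\gamma=\frac\eps{16d},\qquad J=\lceil1/\eps\rceil,\qquad
\ell=\lceil2400\,d^2\eps^{-1}\log J\rceil\le J^2.
$$
Suppose that $n>2500\,d^2\eps^{-1}\log(1/\eps)$. At most $9\eps^{-1}\log J$ of the $t_i$ are smaller than $J^4$. After discarding some indices, we may thus assume that $n=\ell$ and $t_1\ge J^4$.

Let $\zeta$ be a positive integer multiple of $\xi$ which is an algebraic integer. Let $K\subset\CC$ be the normal closure of $\mathbb Q(\zeta)$. Put $\mathbf u=(b^{t_i})_i$ and $\mathbf u'=(b^{t_i'})_i$. We have $t_i-t_i'\ge\eps t_i/2\ge J^3/2$. Since $\zeta$ is irrational, there is $\mathbf p\in\mathbb Z^\ell$ with
\begin{equation}\label{approx}
\mathbf p=\zeta\mathbf u-\zeta\mathbf u'+\mathbf e,\qquad0<|e_i|\ll b^{-\eps t_i}.
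\end{equation}

The conjugates of $\zeta$ generate a free abelian group of rank $r\le d$. Fix a basis of it, and let $\Sigma$ be the set of elements whose coordinates lie in $\{0,\dots,J^2-1\}$. It has $S=J^{2r}$ elements. Let $a$ bound the absolute values of the coordinates of the conjugates of $\zeta$. For any conjugate $\zeta'$ and either choice of sign,
\begin{equation}\label{folner}
|\{\sigma\pm j\zeta':\sigma\in\Sigma,\ 0\le j<J\}|\le S':=(J^2+aJ)^r=S(1+O(\eps)).
\end{equation}
We take
$$
\cP=\{\sigma\mathbf u+\sigma'\mathbf u'+j\mathbf p:\ \sigma,\sigma'\in\Sigma,\ 0\le j<J\},\qquad R=J^{4d+6}.
$$

Let us check that $\cP$ is admissible and has $S^2J$ elements. Suppose that $\sigma u_i+\sigma'u_i'+jp_i=0$ for some $i$, where $\sigma,\sigma'\in\Sigma-\Sigma$ and $|j|<J$. By \eqref{approx},
$$
(\sigma+j\zeta)b^{t_i}+(\sigma'-j\zeta)b^{t_i'}+je_i=0.
$$
The numbers $\sigma+j\zeta$ and $\sigma'-j\zeta$ are algebraic integers of $K$ whose conjugates are $O(J^2)$. Each of them is therefore either zero or of modulus at least $J^{-O(1)}$. If the first is nonzero, then the first term dominates, since $t_i-t_i'\ge J^3/2$. So it is zero. The second is then zero as well, since $\eps t_i\ge J^3$. As $e_i\ne0$, we get $j=0$ and $\sigma=\sigma'=0$.

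We have $\ell^2|\ell\cP|\le\ell^{2r+3}|\cP|\le R|\cP|=\Lambda$. Moreover,
$$
\Lambda=S^2JR\le J^{8d+7}\le J^{12d},
$$
so that $\Lambda^{1/\ell}\le1+\eps$. Thus \eqref{hyp} holds. The error terms of Lemma~\ref{local} will be controlled by
\begin{equation}\label{errors}
\frac{2\log^2\Lambda}\ell\le\frac\eps8\log J,\qquad
\ell\eta\ll\frac{\ell^3}R\ll\eps,\qquad\frac{\ell\log J}{t_1}\ll\eps.
\end{equation}

Let $\omega$ be a nonzero coefficient of $\Delta(\tau)$. We estimate it at each place $v$ of $K$, normalizing $|\cdot|_v$ to extend the usual or the $p$-adic absolute value of $\mathbb Q$. A point of $\cZ$ has the form $z=\sigma\mathbf u+\sigma'\mathbf u'+j\mathbf p+\tau_s$ with $1\le s\le R$.

\smallskip
(1) Let $v$ be archimedean, given by an embedding $\iota$ of $K$ in $\CC$. By Cauchy's inequality, $|\omega|_v$ is at most the maximum of $|(\iota\Delta)(\tau)|$ over the complex $\tau$ with coordinates of modulus $1$. Since $K$ is normal, $\zeta=\iota(\zeta')$ for a conjugate $\zeta'$ of $\zeta$. By \eqref{approx}, the image of $z$ is
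$$
\iota(\sigma+j\zeta')\,\mathbf u+\iota(\sigma'-j\zeta')\,\mathbf u'+\tau_s+j\mathbf e.
$$
In view of \eqref{folner}, Lemma~\ref{local} applies with $h=4$, $B\ll J^2$ and
$$
(\lambda_q)=(1,\ \rho+\gamma,\ 0,\ -\eps)\log b,\qquad
(N_q)=(S',\ S'^2,\ S'^2R,\ S^2RJ).
$$
Using \eqref{errors}, we obtain
\begin{equation}\label{arch}
\frac\ell{w_0}\log|\omega|_v\le\Bigl((1+\rho+\gamma)\log S-\frac78\eps\log J+O(\eps)\Bigr)\log b+o(1).
\end{equation}

(2) Let $v$ divide $b$. Extend $|\cdot|_v$ to $K(\tau)$ by the Gauss norm, so that $|\omega|_v\le|\Delta|_v$. We write
$$
z=(j\mathbf p+\tau_s)+\sigma'\mathbf u'+\sigma\mathbf u.
$$
Lemma~\ref{local} applies with $h=3$, $B=1$ and
$$
(\lambda_q)=(0,\ -\max\{0,\rho-\gamma\},\ -1)\log|b|_v^{-1},\qquad
(N_q)=(RJ,\ RJS,\ RJS^2).
$$
It gives
\begin{equation}\label{nonarch}
\frac\ell{w_0}\log|\omega|_v\le\Bigl(-(1+\rho-\gamma)\log S+\frac18\eps\log J+O(\eps)\Bigr)\log|b|_v^{-1}+o(1).
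\end{equation}

(3) At every other place, $|\omega|_v\le1$.

\smallskip
Put $d_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. Then $\sum_{v\mid\infty}d_v=1$ and $\sum_{v\mid b}d_v\log|b|_v^{-1}=\log b$. We insert \eqref{arch} and \eqref{nonarch} in the product formula $\sum_vd_v\log|\omega|_v=0$ and let $H\to\infty$. This yields
$$
0\le2\gamma\log S-\frac34\eps\log J+O(\eps).
$$
Since $2\gamma\log S\le\frac14\eps\log J$, we get $\log J=O(1)$. This is false when $\eps$ is small enough.
\end{proof}

\section{Recurrence times in the expansion of an algebraic number}

In this section the implied constants are absolute. By the $n$-block at $t$ we mean the word $x_{t+1}\ldots x_{t+n}$. If the $n$-blocks at $t$ and $T$ coincide, then $\|(b^T-b^t)\xi\|\le b^{-n}$.

\begin{proof}[Proof of Theorem~\ref{thm3}]
Let $m_0\ge48$ be an integer with $1/(8m_0)\le\eps_0$. Put $\eps=1/(8m)$ and $\gamma=\eps/(16d)$. The integers $t<1/\eps$ contribute $O(\log m)$ to the sum, and we disregard them.

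Let $t\in\cT(k,m)$, $n=\lceil t/m\rceil$ and $s=\ret(t,n)$. If $s<n/4$, then the $(n+s)$-block at $t$ has period $s$, and we replace $s$ by a multiple of it in $[n/4,n/2)$. In all cases we obtain an integer $s$ with $t/(4m)\le s\le kt/m$ such that the expansions at $t$ and at $T=t+s$ agree for at least $n/2$ digits. Since $T\le2t$, we have
$$
\|(b^T-b^t)\xi\|\le b^{-\eps T},\qquad1-8k\eps\le t/T\le1-\eps.
$$
We can thus divide the integers $t$ into $O(dk)$ classes, in each of which $|t-\rho T|\le\gamma T$ for a fixed $\rho\in[0,1-\eps]$.

Fix a class. Let $T_1$ be its smallest value of $T$, and let $T_{i+1}$ be its smallest value which is at least $(1+\eps)T_i$. By Theorem~\ref{thm4}, this process stops after $O(d^2\eps^{-1}\log m)$ steps. Every value of $T$ in the class lies in some interval $[T_i,(1+\eps)T_i)$. The corresponding $t$ are at least $T_i/2$ and lie in an interval of length $2\eps T_i$. As $T_i\ge1/\eps$, their reciprocals add up to at most $6\eps$. Hence each class contributes $O(d^2\log m)$.
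\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
We may assume that $d^3k\delta<1$. Let $\kappa=\lceil\sqrt{k/(d^3\delta)}\,\rceil$. Let $N$ be so large that $m=2N^\delta$ exceeds $m_0$ and $3\kappa$. Let $\mathcal E$ be the set of $t\le N$ which have the property stated in the theorem.

Let $X$ be a power of $2$ with $m\le X\le N$, and put $n=\lceil2X/m\rceil\le3X/m$. For $t\in\mathcal E\cap[X,2X)$ we have $t^{1-\delta}\ge2X/m$, so the $n$-block at $t$ is a subword of $\bfy$. Cut $[X,2X)$ into at most $X/(\kappa n)+1$ intervals of at most $\kappa n$ integers. In each of them, for all but at most $kn$ elements $t$ of $\mathcal E$, the $n$-block at $t$ occurs again at a later point of the interval. Such a $t$ belongs to $\cT(3\kappa,m)$. The reciprocals of the exceptions in $[X,2X)$ add up to at most $k/\kappa+3k/m\le2k/\kappa$. By Theorem~\ref{thm3},
$$
\sum_{t\in\mathcal E}\frac1t\ll d^3\kappa\log m+\frac k\kappa\log N.
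$$
We divide by $\log N$ and let $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Put $m'=48kmm_0$. Let $X$ be a power of $2$ with $m'\le X\le N/4$, and put $n=\lceil2X/m'\rceil\le3X/m'$. The range $[X,2X)$ contains
$$
\lfloor X/(2kn)\rfloor\ge\max\{8m,\ X/(4kn)\}
$$
consecutive intervals of $2kn$ integers. Call such an interval clean if the $n$-blocks at its points all lie within one of the $m$ given words. Each of the $m-1$ cuts prevents at most two intervals from being clean, so at least $X/(8kn)$ intervals are clean.

At the points of a clean interval there are at most $kn$ distinct $n$-blocks. Hence at least $kn$ of its points $t$ satisfy
$$
\ret(t,\lceil t/m'\rceil)\le\ret(t,n)<2kn\le6kt/m'.
$$
The reciprocals of the elements of $\cT(6k,m')\cap[X,2X)$ therefore add up to at least $1/16$. Summing over $X$ and applying Theorem~\ref{thm3}, we obtain
$$
\log N\ll d^3k\log(48kmm_0).
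$$
If $km\le m_0$, this bounds $N$ effectively in terms of $\xi$ and $b$. Otherwise $48kmm_0\le(km)^3$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
The number is irrational and its $b$-ary expansion is $\bfx$. Choose $k$ such that $\bfy$ is $k$-linear. A word obtained from a subword of $\bfy$ by $q$ operations is the concatenation of at most $2q+1$ words, each of which is a letter or a subword of $\bfy$. If the number were algebraic of degree $d$, then Theorem~\ref{thm1} would give $k(2N^\delta+1)\ge N^{c/(d^3k)}$ for infinitely many $N$. This is false for $\delta<c/(d^3k)$.
\end{proof}

\end{document}
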